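\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\alph*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\sR}{{}^*\!R}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title[On generalized $e$-Harish-Chandra theory]{On generalized $e$-Harish-Chandra theory for finite groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a connected reductive group with a Frobenius endomorphism $F$, and let $e\geq 1$. We give a short, case-free proof that generalized $e$-Harish-Chandra theory holds in every Lusztig series of $G^F$. This contains Hollenbach's theorem on the quasi-isolated series of exceptional groups. The Glauberman correspondence moves the question to an extension field, where a large prime is available and elementary block theory applies.
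\end{abstract}

\maketitle

\section{Introduction}

Malle and Robinson \cite{MR} conjectured that the number $l(B)$ of irreducible Brauer characters in an $\ell$-block $B$ is at most $\ell^{s(B)}$, where $s(B)$ is the sectional rank of a defect group. In order to compute $l(B)$ for the quasi-isolated blocks of the exceptional groups of Lie type, Hollenbach \cite{Ho} proved that generalized $e$-Harish-Chandra theory holds in the corresponding Lusztig series. His proof lists the $e$-cuspidal pairs type by type and decomposes their Lusztig inductions with the help of a computer. Here we give one argument for all types and all series.

Let $G$ be a connected reductive group, let $F$ be the Frobenius endomorphism of an $\mathbb{F}_q$-structure on $G$, and let $e\geq1$. Following \cite[2.2.1]{En}, one says that \textbf{generalized $e$-Harish-Chandra theory} holds in a Lusztig series $\cE(G^F,s)$ if each $\chi$ in the series admits an $e$-cuspidal pair $(L,\lambda)$, unique up to $G^F$-conjugacy, and an integer $a\neq0$ with
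\begin{equation}\label{eq:main}
\sR_{L\subseteq P}^G\,\chi=a\sum_{g\in N_{G^F}(L)/N_{G^F}(L,\lambda)}{}^g\lambda
\end{equation}
for all parabolic subgroups $P$ with Levi complement $L$. The notation, including the order relation $\ll_e$ on pairs, is recalled in Section~\ref{sec:large}.

\begin{restatable}{thm}{MainTheorem}\label{thm:main}
Let $G$ be connected reductive with Frobenius endomorphism $F$, let $e\geq1$ and let $\chi\in\Irr(G^F)$. The $e$-cuspidal pairs $(L,\lambda)\ll_e(G,\chi)$ form a single $G^F$-conjugacy class, and each of them satisfies \eqref{eq:main} with an integer $a\neq0$ independent of $P$.
\end{restatable}

Any pair satisfying \eqref{eq:main} lies below $(G,\chi)$, so the theory holds in every Lusztig series. In particular we recover Hollenbach's main theorem.

\begin{cor}[{\cite[Theorem 1.1]{Ho}}]\label{cor:Ho}
Let $G$ be simple and simply connected, either of exceptional type or with $G^F={}^3\!D_4(q)$. Let $\ell\nmid q$ be a good prime, with $\ell\neq3$ for ${}^3\!D_4(q)$, and let $e$ be the order of $q$ modulo $\ell$. Then generalized $e$-Harish-Chandra theory holds in $\cE(G^F,s)$ for each quasi-isolated semisimple $\ell'$-element $s\in G^{*F}$.
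\end{cor}

For unipotent characters, Theorem~\ref{thm:main} was proved case by case by Brou\'e, Malle and Michel \cite{BMM}. Enguehard \cite[2.2.4]{En} treated the $\ell'$-series at good primes when the centre is connected and the Mackey formula holds. Kessar and Malle \cite{KM} settled most quasi-isolated series of exceptional groups for $e\leq2$. After \cite{Ho}, Rossi \cite{Ro} extended Enguehard's result, still assuming the Mackey formula and a suitable prime $\ell$, and predicted a partition into $e$-Harish-Chandra series for every $e$. Cotner \cite{Co} has since proved the Mackey formula in general. The shortest earlier route to Corollary~\ref{cor:Ho} that we know combines \cite{En}, \cite{Ro} and \cite{Co}. It rests on the case analysis of \cite{BMM}, the Jordan decomposition of characters, the classification of blocks in \cite{CE99} and the Mackey formula. Our proof uses none of these.

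There are two steps. In Section~\ref{sec:large} we suppose that a large prime $\ell$ is available. Lusztig restriction can then be read off from character values, and one congruence of central characters gives both uniqueness and $a\neq0$. The link between Lusztig restriction and blocks goes back to \cite{BMM,CE99}. In particular, Proposition~\ref{prop:res}(c) is a special case of \cite[Theorem 2.5]{CE99}, and its proof repeats a linear independence result of Geck and Hiss \cite{GH}. The non-vanishing is an instance of Brauer's theorem on major subsections \cite{Br}. We prove all three directly.

In Section~\ref{sec:base} we create a large prime by passing to $\mathbb{F}_{q^r}$ for a large prime $r$. The idea of carrying Lusztig restriction along the Glauberman correspondence, and of bounding multiplicities to make the comparison exact, is due to Cotner \cite{Co}, who builds on Digne \cite{Di}. Proposition~\ref{prop:bc} is a variant of a special case of \cite[Theorem 1.2]{Co}. Cotner's proof needs independence of the parabolic subgroup \cite{GRV} and the Mackey formula for large $q$. In our situation the counting argument of Proposition~\ref{prop:res} makes both unnecessary. To our knowledge this shortcut and the combination of the two steps are new.

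In Section~\ref{sec:basic} we deduce the description of basic sets in \cite[Theorem 1.2]{Ho}, now for all blocks.

\begin{restatable}{cor}{BasicSets}\label{cor:basic}
Let $G$, $F$, $\ell$ and $e$ be as in Corollary~\ref{cor:Ho}, and let $B=b_{G^F}(L,\lambda)$ be any $\ell$-block of $G^F$. The irreducible constituents of $R_L^G(\lambda)$ form an ordinary basic set for $B$. In particular, $l(B)$ is their number.
\end{restatable}

We do not recompute the numerical values of $l(B)$, from which the Malle--Robinson inequality is checked in \cite{Ho}.

\section{Generalized $e$-Harish-Chandra theory at large primes}\label{sec:large}

From now on $G$ is connected reductive in characteristic $p$, with Frobenius endomorphism $F$ over $\mathbb{F}_q$. On the cocharacter group of an $F$-stable torus $S$, the map $F$ acts as $q\phi_S$ with $\phi_S$ of finite order. Let $S_e$ be the subtorus defined by the kernel of $\Phi_e(\phi_S)$, where $\Phi_e$ is the $e$-th cyclotomic polynomial. We call $S$ an \textbf{$e$-torus} if $S=S_e$. The centralizers of $e$-tori are the \textbf{$e$-split} Levi subgroups. Such a subgroup $M$ equals $C_G(Z^\circ(M)_e)$, so its own $e$-split Levi subgroups are those of $G$ that it contains.

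Consider pairs $(L,\lambda)$ with $L$ an $e$-split Levi subgroup and $\lambda\in\Irr(L^F)$. Write $(L,\lambda)\leq_e(M,\mu)$ if $L\subseteq M$ and $\lambda$ is a constituent of the Lusztig restriction $\sR_{L\subseteq P}^M\,\mu$ for some parabolic subgroup $P$ of $M$ with Levi complement $L$. Let $\ll_e$ be the transitive closure of $\leq_e$. Its minimal elements are the \textbf{$e$-cuspidal pairs}. By dimension, every pair lies above one of them. We shall use the following reduction twice.

\begin{lem}\label{lem:reduction}
Let $\chi\in\Irr(G^F)$. Suppose that the $e$-cuspidal pairs $(L,\lambda)\ll_e(G,\chi)$ are all $G^F$-conjugate, and that for each of them $\sR_{L\subseteq P}^G\,\chi$ is non-zero and independent of $P$. Then Theorem~\ref{thm:main} holds for $\chi$.
\end{lem}

\begin{proof}
Being independent of $P$, the function $\sR_{L\subseteq P}^G\,\chi$ is $N_{G^F}(L)$-invariant. If $\mu$ is one of its constituents, choose an $e$-cuspidal pair $(L',\lambda')\ll_e(L,\mu)$. This pair is conjugate to $(L,\lambda)$. Hence $L'=L$, and $\mu=\lambda'$ is $N_{G^F}(L)$-conjugate to $\lambda$.
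\end{proof}

For a prime $\ell\neq p$, let $\cE(G^F,\ell')$ be the set of constituents of the Deligne--Lusztig characters $R_T^G(\theta)$ with $\theta$ of order prime to $\ell$. These characters have $Z(G)^F_\ell$ in their kernels, because $Z(G)^F$ acts on $R_T^G(\theta)$ through $\theta$. We need two standard facts, valid for any $F$-stable Levi subgroup $M$ and any choice of $P$.
\begin{enumerate}[label=(R\arabic*)]
\item Let $f$ be a class function on $G^F$ and let $m\in M^F$ have semisimple part $t$. Then $(\sR_{M\subseteq P}^Gf)(m)$ is a linear combination of values of $f$ at elements with semisimple part $t$. It equals $f(m)$ if $C_G^\circ(t)\subseteq M$. Both statements are read off from the character formula \cite[12.2]{DM}.
\item The map $\sR_{M\subseteq P}^G$ sends $\cE(G^F,\ell')$ into $\mathbb{Z}\cE(M^F,\ell')$. This holds because Lusztig induction preserves Lusztig series \cite[Corollary 6]{Lu}.
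\end{enumerate}

For the rest of this section we make the following assumption. It is inherited by $F$-stable Levi subgroups. The prime in it is auxiliary and is unrelated to the prime in Corollary~\ref{cor:Ho}.

\begin{assumption}\label{ass}
We are given an integer $n\geq1$ and a prime $\ell>2n$, different from $p$, and $d$ is the order of $q$ modulo $\ell$. For each $F$-stable maximal torus $T$, with Weyl group $W(T)=N_G(T)/T$,
\begin{enumerate}
\item $\ell$ divides neither $|W(T)|$ nor the order of $\phi_T$;
\item $|W(T)^F|\leq n$, and $F$ has at most $n$ orbits on the roots of $G$ relative to $T$.
\end{enumerate}
\end{assumption}

Write $g_\ell$ for the $\ell$-part of an element $g$. For a $d$-split Levi subgroup $M$ put
\[
Z_M=Z(M)^F_\ell,\qquad \Omega_M=\{m\in M^F\mid C_G(m_\ell)\subseteq M\}.
\]

\begin{lem}\label{lem:half}
Let $M$ be a $d$-split Levi subgroup of $G$.
\begin{enumerate}
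\item The centralizer in $G$ of any $\ell$-element of $G^F$ is a $d$-split Levi subgroup, and $M=C_G(Z_M)$.
\item The set $\Omega_M$ contains at least half of every coset of $Z_M$ in $M^F$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) This is well known. Let $T$ be an $F$-stable maximal torus, $A\subseteq T^F$ an $\ell$-subgroup and $C=C_G(A)$. Since $\ell\nmid|W(T)|$, the prime $\ell$ is good, $C$ is connected and is a Levi subgroup, and $\ell\nmid|Z(C)/Z^\circ(C)|$; see \cite[13.12, 13.16]{CE04}. So $A\subseteq Z^\circ(C)^F$. The only integer $k$ prime to $\ell$ with $\ell\mid\Phi_k(q)$ is $k=d$. By Assumption~\ref{ass}(a) it follows that $A\subseteq Z^\circ(C)_d$, and $C=C_G(Z^\circ(C)_d)$ is $d$-split. For $A=Z_M$, the $d$-tori $Z^\circ(C)_d\subseteq Z^\circ(M)_d$ have the same rational $\ell$-elements. They are therefore equal, and $C=M$.

(b) Let $m\in M^F$, and let $T$ be an $F$-stable maximal torus of $M$ containing $m_\ell$. For $z\in Z_M$ the group $C_G(zm_\ell)$ is connected. So $zm\in\Omega_M$ unless $\alpha(zm_\ell)=1$ for some root $\alpha$ that is not a root of $M$. By (a), such an $\alpha$ is non-trivial on $Z_M$, so it excludes at most $|Z_M|/\ell$ elements $z$. Roots in the same $F$-orbit exclude the same elements. Altogether at most $n|Z_M|/\ell<|Z_M|/2$ elements are excluded.
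\end{proof}

Fix a maximal ideal $\fp$ of the ring of algebraic integers containing $\ell$. Congruences in this section are modulo $\fp$, in the localization at $\fp$. For an irreducible character $\chi$ and a union $K$ of conjugacy classes, let
\[
\omega_\chi(K)=\frac1{\chi(1)}\sum_{g\in K}\chi(g)
\]
be the value of the central character. It is an algebraic integer.

\begin{prop}\label{prop:res}
Let $\chi\in\cE(G^F,\ell')$, let $M$ be $d$-split and put $f=\sR_{M\subseteq P}^G\,\chi$.
\begin{enumerate}
\item The function $f$ is constant on the cosets of $Z_M$ and agrees with $\chi$ on $\Omega_M$. These properties determine $f$, so $f$ is independent of $P$.
\item We have $\langle f,f\rangle\leq2n$.
\item If $\mu$ is a constituent of $f$, then $\omega_\chi(K)\equiv\omega_\mu(K\cap M^F)$ for every union $K$ of conjugacy classes of $G^F$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By (R2), every constituent of $f$ has $Z_M$ in its kernel. If $m\in\Omega_M$ has semisimple part $t$, then $C_G(t)\subseteq C_G(m_\ell)\subseteq M$, so $f(m)=\chi(m)$ by (R1). Every coset of $Z_M$ meets $\Omega_M$ by Lemma~\ref{lem:half}(b).

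(b) For $g\in G^F$, let $c(g)$ be the number of cosets $hM^F$ in $G^F$ with $h^{-1}gh\in\Omega_M$. By (a) and Lemma~\ref{lem:half}(b),
\[
\langle f,f\rangle\leq\frac2{|M^F|}\sum_{m\in\Omega_M}|\chi(m)|^2=\frac2{|G^F|}\sum_{g\in G^F}c(g)\,|\chi(g)|^2 .
\]
It suffices to show that $c(g)\leq n$, and for this we may assume $g\in\Omega_M$. Take an $F$-stable maximal torus $T$ of $M$ containing $g_\ell$, and put $W_M=N_M(T)/T$. If $h^{-1}gh\in\Omega_M$, then $h^{-1}Th\subseteq M$, so $hM$ meets $N_G(T)$. The intersection gives an $F$-stable coset $wW_M$ in $W(T)$, which determines $hM^F$. The non-empty fibres of $w\mapsto w^{-1}F(w)$ have $|W(T)^F|\leq n$ elements. Hence at most $n|W_M|$ elements $w$ satisfy $w^{-1}F(w)\in W_M$, and there are at most $n$ such cosets.

(c) Choose $z\in Z_M\cap\Omega_M$, so that $C_G(z)=M$. By (a), $\chi(zy)=f(y)$ for all $\ell$-regular $y\in M^F$. Let $f'$ be the component of $f$ in those $\ell$-blocks of $M^F$ that do not induce to the block of $\chi$. Brauer's second main theorem \cite[Theorem 5.2]{Na} says that no Brauer character of these blocks occurs in $y\mapsto\chi(zy)$. So $f'$ vanishes on $\ell$-regular elements.

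Now take any element $xy\in M^F$, with $\ell$-part $x$ and $\ell'$-part $y$, and put $C=C_M(x)$. Applying (a) to $C\subseteq M$ and the constituents of $f'$, and then (R1), we get
\[
f'(xy)=(\sR_C^Mf')(xy)=(\sR_C^Mf')(y)=0 .
\]
Thus $f'=0$, and the block of $\mu$ induces to that of $\chi$. By the definition of block induction, this is the stated congruence.
\end{proof}

\begin{thm}\label{thm:large}
Under Assumption~\ref{ass}, Theorem~\ref{thm:main} holds for $e=d$ and all $\chi\in\cE(G^F,\ell')$.
\end{thm}

\begin{proof}
We verify the hypotheses of Lemma~\ref{lem:reduction}. Independence of $P$ is Proposition~\ref{prop:res}(a). Let $(L,\lambda)\ll_d(G,\chi)$ be $d$-cuspidal. Put $Z=Z_L$ and $N=N_{G^F}(L)$, so that $N=N_{G^F}(Z)$ by Lemma~\ref{lem:half}(a). Applying (R2) and Proposition~\ref{prop:res}(c) along a chain from $(G,\chi)$ down to $(L,\lambda)$, we find that $\lambda\in\cE(L^F,\ell')$ and
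\begin{equation}\label{eq:central}
\omega_\chi(K)\equiv\omega_\lambda(K\cap L^F)\qquad\text{for all classes $K$ of $G^F$.}
\end{equation}

\emph{Non-vanishing.} If $g\in L^F$ and $g_\ell\notin Z$, then $C=C_L(g_\ell)$ is a proper $d$-split Levi subgroup of $L$, and $\lambda(g)=(\sR_C^L\lambda)(g)=0$ by (R1). So $\lambda$ restricts to a multiple of the regular character on a Sylow $\ell$-subgroup of $L^F/Z$. It therefore has defect zero as a character of $L^F/Z$, that is, the integer $|L^F:Z|/\lambda(1)$ is prime to $\ell$. Put
\[
\Lambda=\frac{|L^F:Z|}{\lambda(1)}\sum_{w\in N/L^F}{}^w\lambda .
\]
Characters of defect zero are linearly independent modulo $\fp$, since up to unit factors their values are the coefficients of distinct block idempotents. The group $N/L^F$ is a section of the Weyl group, so its order is prime to $\ell$. Hence $\Lambda\not\equiv0$.

Let $g\in\Omega_L$ be any element with $\Lambda(g)\not\equiv0$. One exists by Lemma~\ref{lem:half}(b). Put $H=C_{G^F}(g)$, so that $Z\subseteq H\subseteq L^F$. For some $w$ we have ${}^w\lambda(g)\not\equiv0$, while $|L^F:H|\cdot{}^w\lambda(g)/\lambda(1)$ is an algebraic integer. This forces $\ell\nmid|H:Z|$, so $Z$ is the unique Sylow $\ell$-subgroup of $H$.

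Let $K$ be the $G^F$-class of $g$. If $h\in G^F$ and $hgh^{-1}\in L^F$, then $h^{-1}Zh\subseteq H$, whence $h\in N$. So $K\cap L^F$ is the $N$-class of $g$, and \eqref{eq:central} becomes
\begin{equation}\label{eq:value}
\omega_\chi(K)\equiv\frac1{\lambda(1)|H|}\sum_{h\in N}\lambda(hgh^{-1})=\frac{\Lambda(g)}{|H:Z|}\not\equiv0 .
\end{equation}
In particular $(\sR_L^G\chi)(g)=\chi(g)\neq0$.

\emph{Uniqueness.} Let $(L',\lambda')\ll_d(G,\chi)$ be another $d$-cuspidal pair. By \eqref{eq:value} and by \eqref{eq:central} for this pair, $K$ meets $L'^F$. So some conjugate of $Z_{L'}$ lies in $H$, and hence in $Z$. By symmetry $|Z_{L'}|=|Z|$. After conjugating we may assume $Z_{L'}=Z$, and then $L'=L$.

Define $\Lambda'$ from $\lambda'$ as above. The computation in \eqref{eq:value} applies to $\lambda'$ with the same $g$, and gives $\Lambda'(g)\equiv\Lambda(g)$. Exchanging the two pairs, we see that $\Lambda\equiv\Lambda'$ at every point of $\Omega_L$ where either is non-zero modulo $\fp$. Thus $\Lambda\equiv\Lambda'$ on $Z\Omega_L=L^F$. By linear independence, $\lambda'$ is $N$-conjugate to $\lambda$.
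\end{proof}

\section{$e$-cuspidal pairs under base change}\label{sec:base}

We now drop Assumption~\ref{ass}. Let $G$, $F$ and $e$ be arbitrary, and let $W$ be the Weyl group of $G$. Choose a prime $r$ larger than all of the following finitely many numbers:
\begin{itemize}
\item $6$, $e$, $p$, $|G^F|$ and $2|W|$;
\item the order of $\phi_T$, for each $F$-stable maximal torus $T$;
\item $2\,|\langle\sR_{L\subseteq P}^M\,\mu,\lambda\rangle|$, for all $F$-stable Levi subgroups $L\subseteq M$ of $G$, all $P$, and all $\lambda\in\Irr(L^F)$ and $\mu\in\Irr(M^F)$.
\end{itemize}
Put $d=er$. As $d>6$, Zsigmondy's theorem \cite{Zs} provides a prime $\ell\neq p$ modulo which $q$ has order $d$. Then $d\mid\ell-1$, so $\ell>r$.

For a subgroup $H$ of $G$, write $\tilde H=H\times\dots\times H$ with $r$ factors. Let $\sigma$ be the cyclic shift of the factors of $\tilde G$, and put
\[
\tilde F=\sigma\circ(F\times\dots\times F).
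\]
This is a Frobenius endomorphism of $\tilde G$ over $\mathbb{F}_q$ that commutes with $\sigma$, and $\tilde G^{\tilde F}\cong G^{F^r}$. We identify $G$ with the diagonal $\tilde G^\sigma$.

\begin{lem}\label{lem:levi}
The group $\tilde G$ with $\tilde F$ satisfies Assumption~\ref{ass} for $\ell$ and $n=|W|$. Its $d$-split Levi subgroups are the $\tilde G^{\tilde F}$-conjugates of the groups $\tilde L$, where $L$ is $e$-split in $G$. The same holds with any $F$-stable Levi subgroup in place of $G$.
\end{lem}

\begin{proof}
The conditions on $r$ pass to Levi subgroups, so we only treat $G$. Fix an $F$-stable maximal torus $T_0$, with $W=W(T_0)$ and $\phi=\phi_{T_0}$. The rational conjugacy classes of $\tilde F$-stable maximal tori correspond to the $W^r$-classes in the coset $W^r\phi\sigma$, where $\phi$ acts diagonally \cite[3.23]{DM}. The $r$-part of an element of this coset lies in $W^r\sigma$, and is $W^r$-conjugate to $\sigma$ by Sylow's theorem. So each class contains an element that commutes with $\sigma$, hence is of the form $(w,\dots,w)\phi\sigma$. This shows that every $\tilde F$-stable maximal torus is $\tilde G^{\tilde F}$-conjugate to $\tilde T$ for some $F$-stable maximal torus $T$ of $G$.

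The Weyl group of $\tilde T$ is $W(T)^r$ and $\phi_{\tilde T}=\phi_T\sigma$, which gives Assumption~\ref{ass}(a). An $\tilde F$-fixed element of $W(T)^r$ is determined by its first component, and every $\tilde F$-orbit of roots meets the first factor. Moreover $G$ has at most $|W|$ roots, because at most half of the elements of $W$ are reflections. This gives Assumption~\ref{ass}(b), and $\ell>r>2|W|$.

Let $S\subseteq G$ be an $F$-stable torus. A common eigenvector of $\phi_S$ and $\sigma$, with eigenvalues $\zeta$ and $\eta$, has eigenvalue $\zeta\eta$ under $\phi_{\tilde S}$. This has order $er$ exactly when $\zeta$ has order $e$ and $\eta\neq1$. Therefore
\[
(\tilde S)_d=\{(s_1,\dots,s_r)\in(S_e)^r\mid s_1\cdots s_r=1\}.
\]
The centralizer of this $d$-torus is $C_G(S_e)^r$, so $\tilde L$ is $d$-split whenever $L$ is $e$-split. Conversely, after conjugation any $d$-torus $D$ of $\tilde G$ lies in some $(\tilde T)_d$. Both $\phi_T$ and $\sigma$ are powers of $\phi_T\sigma$, so both stabilize its cocharacter group. Hence the $r$ projections of $D$ are all equal to one $F$-stable subtorus $S\subseteq T_e$, and $C_{\tilde G}(D)=C_G(S)^r$.
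\end{proof}

Let $M$ be an $F$-stable Levi subgroup of $G$. The fixed points of $\sigma$ in $\tilde M^{\tilde F}$ form $M^F$, so $|\tilde M^{\tilde F}|\equiv|M^F|\not\equiv0\pmod r$. The \textbf{Glauberman correspondence} \cite[Theorems 13.1 and 13.14]{Is} is then a bijection $\mu\mapsto\tilde\mu$ from $\Irr(M^F)$ onto the set of $\sigma$-invariant characters in $\Irr(\tilde M^{\tilde F})$. It is characterized by
\begin{equation}\label{eq:glauberman}
\tilde\mu|_{M^F}\in\varepsilon_\mu\mu+r\,\mathbb{Z}\Irr(M^F)\qquad\text{for some sign }\varepsilon_\mu=\pm1.
\end{equation}

\begin{lem}\label{lem:congruence}
Let $L\subseteq M$ be $F$-stable Levi subgroups of $G$, and let $P$ be a parabolic subgroup of $M$ with Levi complement $L$. For $\lambda\in\Irr(L^F)$ and $\mu\in\Irr(M^F)$,
\[
\langle\sR_{\tilde L\subseteq\tilde P}^{\tilde M}\,\tilde\mu,\tilde\lambda\rangle\equiv\varepsilon_\mu\varepsilon_\lambda\,\langle\sR_{L\subseteq P}^M\,\mu,\lambda\rangle\pmod r .
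\]
\end{lem}

\begin{proof}
For a finite group acting on a variety $X$, let $\cL(h,X)$ be the Lefschetz number of $h$ on cohomology with compact support. This is an integer-valued virtual character, and $\cL(h,X)=\cL(u,X^t)$, where $u$ and $t$ are the $p$-part and the $p'$-part of $h$ \cite[3.2, 3.3]{DL}.

Let $U$ be the unipotent radical of $P$ and $Y=\{x\in M\mid x^{-1}F(x)\in U\}$. An element $(m,l)\in M^F\times L^F$ acts on $Y$ by $x\mapsto mxl^{-1}$. By the definition of Lusztig restriction \cite[11.1, 11.2]{DM},
\begin{equation}\label{eq:lefschetz}
|M^F||L^F|\,\langle\sR_{L\subseteq P}^M\,\mu,\lambda\rangle=\sum_{(m,l)\in M^F\times L^F}\cL((m,l),Y)\,\mu(m^{-1})\lambda(l).
\end{equation}
Define $\tilde Y$ likewise from $\tilde M$, $\tilde U$ and $\tilde F$. Then $\sigma$ acts on $\tilde Y$ with fixed points $Y$. Any $h=tu\in M^F\times L^F$ commutes with $\sigma$ and has order prime to $r$. Hence, modulo $r$,
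\[
\cL(h,\tilde Y)\equiv\cL(h\sigma,\tilde Y)=\cL(u,\tilde Y^{t\sigma})=\cL(u,Y^t)=\cL(h,Y).
\]

Now write down \eqref{eq:lefschetz} for $\tilde\mu$ and $\tilde\lambda$. The summands are algebraic integers and are constant on $\sigma$-orbits, so modulo $r$ only those indexed by $M^F\times L^F$ remain. By the last congruence and \eqref{eq:glauberman}, their sum is congruent to $\varepsilon_\mu\varepsilon_\lambda$ times the right side of \eqref{eq:lefschetz}. Finally, we cancel $|\tilde M^{\tilde F}||\tilde L^{\tilde F}|\equiv|M^F||L^F|$, which is prime to $r$.
\end{proof}

The norm bound of Section~\ref{sec:large} turns this congruence into an equality.

\begin{prop}\label{prop:bc}
Let $L\subseteq M$ be $e$-split Levi subgroups of $G$ and let $\mu\in\Irr(M^F)$. Then $\tilde\mu\in\cE(\tilde M^{\tilde F},\ell')$, and for every parabolic subgroup $P$ of $M$ with Levi complement $L$,
\[
\sR_{\tilde L\subseteq\tilde P}^{\tilde M}\,\tilde\mu=\sum_{\lambda\in\Irr(L^F)}\varepsilon_\mu\varepsilon_\lambda\,\langle\sR_{L\subseteq P}^M\,\mu,\lambda\rangle\,\tilde\lambda .
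\]
\end{prop}

\begin{proof}
The character $\mu$ occurs in some $R_T^M(\theta)$ \cite[7.7]{DL}, and its multiplicity is prime to $r$ by the choice of $r$. By Lemma~\ref{lem:congruence}, $\tilde\mu$ occurs in $R_{\tilde T}^{\tilde M}(\tilde\theta)$. The $\sigma$-invariant linear characters of $\tilde T^{\tilde F}$ form a group of order $|T^F|<\ell$. So $\tilde\theta$ has order prime to $\ell$, which proves the first claim.

By Lemma~\ref{lem:levi}, we may apply Proposition~\ref{prop:res} to $f=\sR_{\tilde L\subseteq\tilde P}^{\tilde M}\,\tilde\mu$. It shows that $f$ is $\sigma$-invariant and that $\langle f,f\rangle\leq2|W|<r$. Thus $f$ has fewer than $r$ constituents, and $\sigma$ fixes each of them. They are therefore of the form $\tilde\lambda$. Their multiplicities have absolute value less than $\sqrt r<r/2$. Both sides of the congruence in Lemma~\ref{lem:congruence} now have absolute value less than $r/2$, so they are equal.
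\end{proof}

\begin{center}
\textsc{Proof of Theorem \ref{thm:main}}
\end{center}

\MainTheorem*

\begin{proof}
Again we verify the hypotheses of Lemma~\ref{lem:reduction}. Let $(L,\lambda)\ll_e(G,\chi)$ be $e$-cuspidal. Proposition~\ref{prop:bc}, applied to each link of a chain, gives $(\tilde L,\tilde\lambda)\ll_d(\tilde G,\tilde\chi)$. It also shows that $\tilde\chi$ and $\tilde\lambda$ lie in $\ell'$-series, so their Lusztig restrictions to $d$-split Levi subgroups do not depend on the parabolic subgroup, by Proposition~\ref{prop:res}(a).

By Lemma~\ref{lem:levi}, each proper $d$-split Levi subgroup of $\tilde L$ is $\tilde L^{\tilde F}$-conjugate to $\tilde C$ for a proper $e$-split Levi subgroup $C$ of $L$. Proposition~\ref{prop:bc} gives $\sR_{\tilde C}^{\tilde L}\tilde\lambda=0$, so $(\tilde L,\tilde\lambda)$ is $d$-cuspidal. By Theorem~\ref{thm:large}, $\sR_{\tilde L}^{\tilde G}\tilde\chi\neq0$. Using Proposition~\ref{prop:bc} once more, we conclude that $\sR_{L\subseteq P}^G\,\chi$ is non-zero and independent of $P$.

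Let $(L',\lambda')\ll_e(G,\chi)$ be a second $e$-cuspidal pair. By Theorem~\ref{thm:large}, the set of elements of $\tilde G^{\tilde F}$ conjugating $(\tilde L,\tilde\lambda)$ to $(\tilde L',\tilde\lambda')$ is non-empty. It is a coset of a subgroup, so its size is prime to $r$. It is also $\sigma$-stable, and hence contains a fixed point $g\in G^F$. Then ${}^gL=L'$, and ${}^g\lambda=\lambda'$ by \eqref{eq:glauberman}.
\end{proof}

\section{On basic sets}\label{sec:basic}

Let $G$, $F$, $\ell$ and $e$ now be as in Corollary~\ref{cor:Ho}. As in \cite{Ho}, we pass to blocks by means of two known results. Neither was used above.

By Cabanes and Enguehard \cite[Theorem 4.1]{CE99}, every $\ell$-block $B$ of $G^F$ is labelled $b_{G^F}(L,\lambda)$ by an $e$-cuspidal pair with $\lambda\in\cE(L^F,\ell')$, in such a way that
\[
\Irr(B)\cap\cE(G^F,\ell')=\{\chi\in\Irr(G^F)\mid(L,\lambda)\ll_e(G,\chi)\}.
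\]
Since $\ell$ is good and prime to $|Z(G)|$, the left side is an \textbf{ordinary basic set} for $B$ by \cite[Theorem A]{Ge}. This means that the restrictions of its members to the $\ell$-regular elements form a basis of $\mathbb{Z}\operatorname{IBr}(B)$.

\BasicSets*

\begin{proof}
By Theorem~\ref{thm:main} and adjunction, $(L,\lambda)\ll_e(G,\chi)$ holds if and only if $\chi$ is a constituent of $R_{L\subseteq P}^G(\lambda)$, whichever $P$ is chosen.
\end{proof}

\end{document}
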